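# Identification and efficient estimation in binary panel models with three periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which binary panel models with unrestricted individual effects admit unbiased estimating functions when three periods are observed. Writing the space of such functions in a basis with an identity block, we reduce the question to plane projective geometry. For analytic models with effects of any finite dimension, the response probability must be a ratio of two linear forms in three functions of the effect. For additive effects we find all admissible error distributions, with no smoothness assumption. They form two explicit families, which solves a problem posed by Davezies, D'Haultfœuille and Mugnier. We further show that the parameter is identified for every continuous design and every distribution of the effect if and only if the errors are logistic or their odds, possibly after reflection, are quadratic in an exponential. Finally, we construct an estimator that attains the semiparametric efficiency bound.

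## 1. Introduction

Consider a panel in which binary responses are generated by
$$
Y_t=1\{\delta_t+x_t^{\mathrm T}\beta+A\ge\varepsilon_t\},\qquad t=1,\dots,T. \tag{1.1}
$$
Here $\mathbf x=(x_1,\dots,x_T)$ collects $p$-dimensional covariates, and the law of the individual effect $A$ given $\mathbf x$ is unrestricted. The errors are independent of each other and of $(\mathbf x,A)$, with known distribution function $F$. We set $\delta_1=0$. The parameter of interest is $\theta=(\delta_2,\dots,\delta_T,\beta^{\mathrm T})^{\mathrm T}$, and $T$ stays fixed as the number of individuals grows.

For logistic $F$, the model goes back to Rasch [19]. Conditioning on $\sum_tY_t$ removes $A$ and gives an estimator that is root-$n$ consistent [1] and efficient [10]. Later developments include maximum score estimation [17], sufficiency under dependent errors [16], functional differencing [4] and its approximate version [8], and moment conditions for dynamic models [9, 12]. For $T=2$, Chamberlain [6] proved two converses to Rasch's result. Unless $F$ is logistic, the semiparametric information is zero, and identification can fail when the covariates are bounded.

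The logistic distribution is no longer the only exception when $T=3$. Johnson [14] found a moment condition when the odds $F/(1-F)$ are a sum of two exponentials. Davezies, D'Haultfœuille and Mugnier [7] studied identification and estimation for this family, its reflection and their analogues for larger $T$. They wrote down the functional equation that governs $T=3$, their equation (2.3), and left the determination of all its solutions open. They also asked whether point identification can be achieved outside their family.

We solve this equation and prove three-period versions of both theorems of Chamberlain. The solutions form two explicit families. The previously known examples lie on the boundary of the first family, and the second family includes distributions with a polynomial tail. The class for which identification holds without exception is much smaller. It consists of the logistic distributions and, up to location, scale and reflection, a single one-parameter family. We also characterize the three-period models that admit moment conditions when the effect is multivariate and enters in a nonadditive way.

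Our starting point is the method that Ma and Zhu [15] developed for sufficient dimension reduction. They represent an unknown subspace by its unique basis with an identity block, and they obtain estimators from the orthogonal complement of the nuisance tangent space. In our problem the unknown subspace is that complement itself, at a fixed covariate value. Its identity-block coordinates are rational functions of finitely many values of $F$. This forces $F$ to be analytic, after which the problem becomes algebraic.

Section 2 gives the parameterization and the efficient score. Section 3 states the classification results, and Section 4 constructs an efficient estimator. Examples appear in Section 5 and a discussion in Section 6. All proofs are in the Appendix.

## 2. The semiparametric formulation

### 2.1. Parameterization of the moment space

From now on $T=3$. We embed (1.1) in a more general model, in which $Y_1,Y_2,Y_3$ are independent given $(\mathbf x,A)$ and
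$$
\Pr(Y_t=1\mid \mathbf x,A=a)=g(v_t,a),\qquad v_t=v_t(\mathbf x;\theta)\in\mathcal V,\quad a\in\mathcal A. \tag{2.1}
$$
Model (1.1) has $g(v_t,a)=F(v_t+a)$ and $v_t=\delta_t+x_t^{\mathrm T}\beta$. Write $v=(v_1,v_2,v_3)$ and $u(a)=\{g(v_t,a)\}_{t=1}^3$. Let $\mathbf p(v,a)\in\mathbb R^8$ be the vector of outcome probabilities.

Every function on $\{0,1\}^3$ extends to a unique polynomial $P$ of degree at most one in each variable. We identify $P$ with its eight coefficients. Conditional independence gives $E\{P(Y)\mid\mathbf x,A=a\}=P\{u(a)\}$, so we define the *moment space*
$$
\mathcal N(v)=\{P: P\{u(a)\}=0\text{ for all }a\in\mathcal A\}.
$$
It is the annihilator of the span of the vectors $\mathbf p(v,a)$.

A basis of $\mathcal N(v)$ is not unique, and an arbitrary choice need not depend regularly on $v$. We therefore normalize as in [15]. Let $r=8-\dim\mathcal N(v)$. Choose $a_1,\dots,a_r$ so that the $r\times8$ matrix of monomials evaluated at $u(a_1),\dots,u(a_r)$ has rank $r$. After reordering its columns, write it as $(H_u,H_l)$ with $H_l$ square and invertible. Then $\mathcal N(v)$ is the column space of
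$$
B(v)=\begin{pmatrix}I_{8-r}\\-H_l^{-1}H_u\end{pmatrix}. \tag{2.2}
$$
The same formula, with the same $a_j$, holds at every $v$ where $\mathcal N(v)$ has this dimension and $H_l$ is invertible. On that set, the entries of $B(v)$ are fixed rational functions of the numbers $g(v_t,a_j)$.

### 2.2. Efficient score

The nuisance parameters are the law of $\mathbf x$ and the conditional law $\pi(\cdot\mid\mathbf x)$ of $A$. The nuisance tangent space $\Lambda$ [3] is the closure of the functions $E\{s(\mathbf x,A)\mid\mathbf x,Y\}$, with $s$ bounded and centered. A centered function $m$ is orthogonal to these exactly when $E(m\mid\mathbf x,A)=0$. If $g$ is continuous and $\pi(\cdot\mid\mathbf x)$ has full support, it follows that
$$
\Lambda^\perp=\{m(Y,\mathbf x)\in L^2: m(\cdot,\mathbf x)\in\mathcal N(v)\text{ almost surely}\}. \tag{2.3}
$$
This description is known; see [4, 14], and [21] for measurement error models.

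Let $S_\theta$ be the score for $\theta$, and let the vector $\mathbf m$ consist of a basis of $\mathcal N(v)$ evaluated at $Y$. Projection onto (2.3) gives the efficient score and the information,
$$
S_{\rm eff}=E(S_\theta\mathbf m^{\mathrm T}\mid\mathbf x)\{E(\mathbf m\mathbf m^{\mathrm T}\mid\mathbf x)\}^{-1}\mathbf m,\qquad \mathcal I=E(S_{\rm eff}S_{\rm eff}^{\mathrm T}). \tag{2.4}
$$
We set $S_{\rm eff}=0$ where $\mathcal N(v)=\{0\}$.

In model (1.1), let $f=F'$. For a direction $h$ in the parameter space, let $w=(\partial v/\partial\theta^{\mathrm T})h$. For $P\in\mathcal N(v)$,
$$
E\{P(Y)h^{\mathrm T}S_\theta\mid\mathbf x\}=\int J_w(a;v)\,\pi(da\mid\mathbf x),\qquad
J_w(a;v)=\sum_{t=1}^3w_tf(v_t+a)\,\partial_tP\{u(a)\}. \tag{2.5}
$$
Thus $h^{\mathrm T}\mathcal Ih=0$ if and only if, almost surely, this integral vanishes for all $P\in\mathcal N(v)$.

## 3. Models with nonzero information

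We begin by listing the conditions. Conditions (A1)–(A2) concern model (2.1), and (B1)–(B2) concern model (1.1).

(A1) (*The response function*). The sets $\mathcal V$ and $\mathcal A$ are connected open subsets of Euclidean spaces, and $g:\mathcal V\times\mathcal A\to(0,1)$ is real analytic.

(A2) (*The indices*). The vector $v$ has a Lebesgue density on $\mathcal V^3$.

(B1) (*The error distribution*). The function $F$ is strictly increasing on $\mathbb R$, has a continuous density $f$, and $f^2/\{F(1-F)\}$ is bounded.

(B2) (*The covariates*). The vector $\mathbf x$ is bounded and has a Lebesgue density on $\mathbb R^{3p}$, and $\beta\ne0$.

(C1) (*The individual effect*). Almost surely, $\pi(\cdot\mid\mathbf x)$ has full support.

### 3.1. General individual effects

**Theorem 1.** *Under conditions (A1)–(A2) and (C1), $\Lambda^\perp\neq\{0\}$ if and only if there is an analytic map $z:\mathcal A\to\mathbb R^3$ such that, for every $s\in\mathcal V$,*
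$$
g(s,a)=\frac{n(s)^{\mathrm T}z(a)}{d(s)^{\mathrm T}z(a)} \tag{3.1}
$$
*for some $n(s),d(s)\in\mathbb R^3$ with $d(s)^{\mathrm T}z\not\equiv0$. In that case*
$$
\det\big[\,n(v_t)-Y_t\,d(v_t)\,\big]_{t=1}^3 \tag{3.2}
$$
*has mean zero given $(\mathbf x,A)$.*

Outside the class (3.1), the information is therefore zero, however $\theta$ enters the model.

**Remark 1.** In (3.1), an individual is a point of the projective plane, and each index value projects that plane onto a line. The determinant (3.2) is the trilinear constraint among three one-dimensional cameras, which is known in computer vision [18]. The content of Theorem 1 is the converse: all index values must share one plane.

### 3.2. Additive individual effects

Let $G=F/(1-F)$ denote the odds. Letting $a\to\pm\infty$ shows that every $P\in\mathcal N(v)$ vanishes at $(0,0,0)$ and $(1,1,1)$. After division by $\prod_t\{1-F(v_t+a)\}$, the equation $P\{u(a)\}=0$ becomes
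$$
\sum_t\alpha_tG(v_t+a)+\sum_{r<s}\alpha_{rs}G(v_r+a)G(v_s+a)=0\quad\text{for all }a. \tag{3.3}
$$
The six coefficients are the remaining values of $P$ on $\{0,1\}^3$, and they may depend on $v$. This is the equation posed in [7]. Put $k(s)=(e^s-1)/s$, with $k(0)=1$.

**Theorem 2.** *Let $F$ be any strictly increasing distribution function on $\mathbb R$. Equation (3.3) has a nonzero solution $\alpha$ for a set of $v$ of positive Lebesgue measure if and only if either*
$$
G(s)=\frac{c_1+c_2e^{\lambda s}}{c_3+c_4e^{-\mu s}},\qquad c_1,c_3\ge0,\quad c_2,c_4,\lambda,\mu>0, \tag{3.4}
$$
*or*
$$
G(s)=c\,\frac{k\{\lambda(s-s_0)\}}{k\{-\mu(s-s_0)\}},\qquad c>0,\quad s_0\in\mathbb R,\quad\lambda,\mu\ge0,\quad\lambda+\mu>0. \tag{3.5}
$$
*In that case it has a nonzero solution for every $v$.*

Every function in (3.4) or (3.5) increases strictly from $0$ to $\infty$, so it defines a distribution. We call these distributions *admissible*. They satisfy (B1), because $G'/G$ is bounded. The three-period examples of [7, 14] are the members of (3.4) with $c_1c_3=0$.

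We call $F$ *logistic* if $\log G$ is affine. We call it *quadratic* if $G(s)$ or $1/G(-s)$ equals
$$
c_1e^{\lambda s}+c_2e^{2\lambda s},\qquad c_1,c_2,\lambda>0. \tag{3.6}
$$
Both kinds belong to (3.4). The parameter $\theta$ is *identified* if no other value, combined with any conditional law of $A$, gives the same law of $(\mathbf x,Y)$.

**Theorem 3.** *Under conditions (B1)–(B2) and (C1), the following hold.*

1. *If $F$ is not admissible, then $\mathcal I=0$.*
2. *Suppose $F$ is admissible but neither logistic nor quadratic. For every $\theta$, covariate law and conditional law $\pi_0$, there is a conditional law $\pi_1$ such that $\mathcal I$ is nonsingular at $(1-\epsilon)\pi_0+\epsilon\pi_1$ for all but finitely many $\epsilon\in[0,1)$.*
3. *If $F$ is logistic or quadratic, then $\theta$ is identified and $\mathcal I$ is nonsingular, for every covariate law and every $\pi$.*
4. *If $F$ is neither logistic nor quadratic, there are a value $\theta$ and a covariate law for which some $\pi$ makes $\mathcal I$ singular and some $\pi$ leaves $\theta$ unidentified.*

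**Remark 2.** Parts 1 and 2 extend Chamberlain's information theorem to three periods. Parts 3 and 4 extend his identification theorem. The quadratic family is the case excluded from the efficiency theorem of [7]. It has a second moment function, and the proof of part 3 shows that the outcome probabilities at a single covariate value with distinct indices determine both index differences. As in [6], we take $F$ as known, whereas [7] leaves the weights in (3.6) unspecified.

## 4. The efficient estimator

Let $F$ be admissible. If (2.4) is computed under a posited law $\pi^*$, the result is still a combination of elements of $\mathcal N(v)$. It is therefore conditionally unbiased for every true $\pi$, and it equals $S_{\rm eff}$ when $\pi^*=\pi$. This is the local efficiency property used in [15, 21]. We now construct an estimator that needs no posited law.

Let $\theta_0$ denote the true value. We use one more condition.

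(C2) (*The parameter set*). The value $\theta_0$ is interior to a compact set $\Theta$. For every other $\theta\in\Theta$, with positive probability the true law of $Y$ given $\mathbf x$ is not a mixture of $\mathbf p\{v(\mathbf x;\theta),a\}$ over $a\in[-\infty,\infty]$.

Take (2.2) with $r$ maximal, and let $\mathbf m(Y,v)$ be given by the columns of $(\det H_l)B(v)$. Its components are analytic in $v$, belong to $\mathcal N(v)$ for all $v$, and form a basis for almost all $v$.

Let $\mathcal X$ be a compact set containing the support of $\mathbf x$. Let $\omega_1,\omega_2,\dots$ be dense in the unit ball of the continuous functions on $\{0,1\}^3\times\mathcal X$. Define
$$
Z(\theta)=\big[2^{-j}\omega_j(0,\mathbf x)\,\mathbf m\{Y,v(\mathbf x;\theta)\}\big]_{j\ge1}\in\ell^2,
$$
$$
U_j(\theta)=\omega_j(Y,\mathbf x)-\sup_aE_\theta(\omega_j\mid\mathbf x,A=a).
$$
The $U_j$ give support function inequalities of the kind used in [2]. Bars denote averages over $n$ independent individuals.

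- *Step 1.* Let $\tilde\theta$ minimize $Q_n(\theta)=\|\bar Z(\theta)\|^2+\sum_j2^{-j}\{\bar U_j(\theta)\}_+^2$ over $\Theta$.
- *Step 2.* Compute $\hat\Delta=\partial\bar Z(\tilde\theta)/\partial\theta^{\mathrm T}$ and $\hat\Omega=n^{-1}\sum_iZ_i(\tilde\theta)Z_i(\tilde\theta)^{\mathrm T}$.
- *Step 3.* Following the regularization idea of [5], set $\hat\Gamma=(\hat\Omega+n^{-1/5}I)^{-1}\hat\Delta$.
- *Step 4.* Set $\hat\theta=\tilde\theta-(\hat\Gamma^{\mathrm T}\hat\Delta)^{-1}\hat\Gamma^{\mathrm T}\bar Z(\tilde\theta)$.

**Theorem 4.** *Let $F$ be admissible. Under conditions (B2) and (C1)–(C2), if $\mathcal I$ is nonsingular, then*
$$
\sqrt n(\hat\theta-\theta_0)=\mathcal I^{-1}n^{-1/2}\sum_{i=1}^nS_{\rm eff}(Y_i,\mathbf x_i)+o_p(1)\to N(0,\mathcal I^{-1})
$$
*in distribution.*

**Remark 3.** For logistic and quadratic $F$, the proof of Theorem 3 shows that nonsingularity and the identification part of (C2) hold automatically.

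## 5. Examples

We illustrate the classification with four examples.

(1) An admissible distribution is analytic, has $\log G(s)=O(|s|)$ as $|s|\to\infty$, and has at least one exponentially decaying tail. The Laplace distribution fails the first property, the normal and extreme value distributions fail the second, and Student's $t$ distributions fail the third. All of them give zero information.

(2) A mixture of two distinct logistic distributions with a common scale has the form (3.4), with $\lambda=\mu$ and $c_1c_3>0$. It may be bimodal, and it lies outside the family of [7]. For any member of (3.4), a moment function is
$$
\det\Big[\big\{(1-Y_t)e^{\lambda v_t},\ Y_te^{-\mu v_t},\ c_1(1-Y_t)-c_3Y_t\big\}^{\mathrm T}\Big]_{t=1}^3 .
$$

(3) The odds $G(s)=(e^s-1)/s$ belong to (3.5). Here $F(s)\sim1/|s|$ as $s\to-\infty$, so the errors have no finite mean. A moment function is
$$
\det\Big[\big\{1-Y_t+v_tY_t,\ Y_t,\ (1-Y_t)e^{v_t}\big\}^{\mathrm T}\Big]_{t=1}^3 .
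$$

(4) The maximum of two independent standard logistic variables has $1/G(-s)=2e^s+e^{2s}$, so its distribution is quadratic. With two periods its information is zero by [6]. With three periods, $\theta$ is identified and efficiently estimable whenever (B2) and (C1) hold.

## 6. Discussion

We have given a complete classification for three periods. We do not obtain the corresponding list for a given $T\ge4$, where solutions need not even be analytic. For standard Laplace errors and $\min(v_1,v_2)\ge\max(v_3,v_4)$, the product
$$
\{(1-Y_1)e^{v_1}-(1-Y_2)e^{v_2}\}\{Y_3e^{-v_3}-Y_4e^{-v_4}\}
$$
is a moment function, because at each $a$ one of its two independent factors has mean zero.

The moment space also bears on another question in [7], namely whether their optimal moment estimator is efficient for $T>3$. Let $G(s)=\sum_{j<T}c_je^{\lambda_js}$ with all $c_j>0$. Suppose the sums $\sum_jk_j\lambda_j$, over nonnegative integers with $\sum_jk_j\le T$, are distinct. For distinct $v_t$, the $T$ odds are linear forms in $z_j=e^{\lambda_ja}$, and any $T-1$ of them are independent. They therefore satisfy one linear relation, which involves all $T$ odds.

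Any moment function gives a polynomial in the odds, of degree at most one in each, that vanishes for all $a$. By the distinctness assumption it vanishes for all $z$. It is then divisible by the linear relation, and hence is a constant multiple of it. Under (B2) and (C1), the moment function of [7] thus generates $\Lambda^\perp$, so their estimator attains the bound. This covers all exponents outside finitely many hyperplanes. We have not treated the remaining exponents, unequal error distributions across periods, or lagged responses.

## Appendix: Technical derivations

### A.1. Preliminaries

We use the following *analytic dichotomy*. Suppose finitely many functions of $a$ depend analytically on a parameter in a connected open set. They are then linearly dependent either for all parameter values or only on a closed null set. Indeed, dependence means that all evaluation determinants vanish, and these are analytic in the parameter.

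We also use three classical facts [11, 20] about the function field $K$ of a smooth, projective, geometrically irreducible real curve of genus $\gamma$.

- (F1) If $K=\mathbb R(\phi,\psi)$ has degree at most two over both $\mathbb R(\phi)$ and $\mathbb R(\psi)$, then $\gamma\le1$.
- (F2) For a divisor $\mathfrak d$, the space $L(\mathfrak d)=\{\phi:\operatorname{div}\phi\ge-\mathfrak d\}\cup\{0\}$ has dimension at least $\deg\mathfrak d+1-\gamma$, with equality if $\deg\mathfrak d>2\gamma-2$.
- (F3) If $\gamma\ge1$, only finitely many automorphisms fix a given point. If $\gamma=0$ and there is a real point, the curve is the projective line.

Call a pair of functions $(\phi,\psi)$ *free* if $1,\phi,\psi,\phi\psi$ are linearly independent. A *relation* is a nonzero polynomial, of degree at most one in each variable, that vanishes at a given triple $(\phi,\psi,\chi)$. It can be written as
$$
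\chi\,P_2(\phi,\psi)-P_1(\phi,\psi),\qquad
\begin{pmatrix}P_1\\P_2\end{pmatrix}=(M_0+\psi M_1)\begin{pmatrix}\phi\\1\end{pmatrix},
$$
with real $2\times2$ matrices $M_0,M_1$. Put $M(\eta)=\eta_0M_0+\eta_1M_1$. A *base point* is a pair $(\xi,\eta)$ of points of the real projective line such that $M(\eta)\xi=0$.

**Lemma 1.** *Let $\phi,\psi,\chi$ be pairwise free. Suppose they are analytic on a connected open set, or strictly increasing and right-continuous on $\mathbb R$. For any relation, $M_0$ and $M_1$ are linearly independent and $\det M(\eta)\not\equiv0$. In particular, there are at most two base points.*

*Proof.* If $M_0,M_1$ are dependent, the relation factors as $\ell(\psi)Q(\phi,\chi)$ with $\ell$ affine and nonzero. If $\det M\equiv0$, the nonzero matrices $M(\eta)$ have rank one and share a row space or a column space. The relation then factors as $\ell(\phi)Q(\psi,\chi)$ or $\ell(\chi)Q(\phi,\psi)$.

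In each case $Q$ vanishes identically along the functions. In the analytic setting this holds because there are no zero divisors. In the monotone setting the factor $\ell$ vanishes at no more than one point, and right-continuity applies. This contradicts freeness. Finally, $\det M$ has at most two projective zeros, and $M$ has rank one at each. ∎

### A.2. Proof of Theorem 1

By (2.3), (A2) and the dichotomy, $\Lambda^\perp\ne\{0\}$ exactly when $\mathcal N(v)\ne\{0\}$ for all $v$. A measurable element of $\mathcal N(v)$ is supplied by (2.2). Write $g_s=g(s,\cdot)$.

*Sufficiency.* Under (3.1), $z(a)$ is orthogonal to the three vectors $n(v_t)-g(v_t,a)d(v_t)$. Hence (3.2) belongs to $\mathcal N(v)$. Let $S_t$ be the span of $n(v_t)$ and $d(v_t)$. If some $S_t$ is a line, then $g_{v_t}$ is constant. If $S_1=S_2$ is a plane, then $(g_{v_1},g_{v_2})$ is not free. Either case gives a relation. Otherwise, the cross products of vectors in $S_1$ and $S_2$ span $\mathbb R^3$, so (3.2) is a nonzero polynomial.

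*Necessity.* We work in the field of quotients of analytic functions on $\mathcal A$. If every $g_s$ is constant, take $z=(1,0,0)$. If some $\phi=g_s$ is nonconstant and no pair is free, take $z=(1,\phi,0)$. We may thus assume that a free pair exists. By the dichotomy, each member of a free pair is free with $g_s$ for almost every $s$.

It suffices to find a three-dimensional space $V$ such that $V\cap g_sV\ne\{0\}$ for a nonnull set of $s$. After clearing denominators, $V$ has an analytic basis $z$. The dichotomy, applied to the six functions $z_j$ and $g_sz_j$, then gives (3.1) for every $s$.

*Case I: for some free pair $(\phi,\psi)$ among the $g_s$, the elements $1,\phi,\phi^2$ are linearly independent over $\mathbb R(\psi)$.*

A Möbius map over $\mathbb R(\psi)$ that fixes $\phi$ must be the identity, since its fixed point equation has degree at most two. For almost every $s$, a relation among $\phi,\psi,g_s$ expresses $g_s$ as the image of $\phi$ under a Möbius map with matrix $M_s$. By Lemma 1, the entries of $M_s(\eta)$ are linear forms without a common factor. It follows that
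$$
M_s\text{ is unique up to a constant factor.} \tag{A.1}
$$

Fix one such index $s'$. For almost every $s$, a relation among $g_s,\psi,g_{s'}$ gives a matrix $M^*$ of the same kind that maps $g_s$ to $g_{s'}$. Therefore
$$
M_{s'}(\eta)\operatorname{adj}M_s(\eta)=c(\eta)M^*(\eta),
$$
where $c$ is a nonzero rational function, homogeneous of degree one. The entries of $M^*$ have no common factor, so $c$ is a real linear form.

At the zero $\eta$ of $c$, both factors on the left are nonzero and their product is zero. Both therefore have rank one. The image of $\operatorname{adj}M_s(\eta)$ is $\ker M_s(\eta)$, and it lies in $\ker M_{s'}(\eta)$. Thus $M_s$ and $M_{s'}$ share a base point.

Since $M_{s'}$ has at most two base points, one of them is a base point of $M_s$ for a nonnull set of $s$. Let $V$ consist of the elements of $\operatorname{span}(1,\phi,\psi,\phi\psi)$ whose associated bilinear forms vanish at this point. It has dimension three, and for these $s$ it contains the numerator and denominator of $g_s$.

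*Case II: for every free pair $(\phi,\psi)$, the element $\phi$ has degree at most two over $\mathbb R(\psi)$.*

Fix a free pair and put $K=\mathbb R(\phi,\psi)$. This is the function field of a real curve with infinitely many real points, and its genus is $\gamma\le1$ by (F1). For almost every $s$, the relation among $\phi,\psi,g_s$ can be solved for $g_s$ and also for $\psi$. Hence $K=\mathbb R(\phi,g_s)$, so the pole divisor $\mathfrak d_s$ of $g_s$ has degree at most two.

Let $o$ be a real point and take $V=L\{(2+\gamma)o\}$. By (F2), $\dim V=3$, and $L\{(2+\gamma)o-\mathfrak d_s\}$ contains some $d\neq0$. Both $d$ and $dg_s$ belong to $V$. ∎

### A.3. Proof of Theorem 2

*Sufficiency.* An admissible $F$ equals $N/D$, where $N$ and $D$ solve the third-order linear differential equation with characteristic roots $-\mu,0,\lambda$, counted with multiplicity. Put $\mathbf N=(N,N',N'')^{\mathrm T}$, define $\mathbf D$ similarly, and let $C$ be the companion matrix. Then
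$$
\mathbf N(s+a)=e^{aC}\mathbf N(s),\qquad \mathbf D(s+a)=e^{aC}\mathbf D(s). \tag{A.2}
$$
Thus (3.1) holds, with $z(a)^{\mathrm T}$ the first row of $e^{aC}$. By Section A.2, $\mathcal N(v)\ne\{0\}$ for all $v$.

For necessity, write $F_s=F(s+\cdot)$. By right-continuity, linear dependence can be checked at rational $a$. The sets defined by dependence below are therefore Borel, and countably many choices in (2.2) cover all $v$.

*Step 1: the logistic case.* If $(F,F_b)$ is not free, the limits at $\pm\infty$ show that $G(a+b)/G(a)$ is constant in $a$. The values $b$ with this property form a group. If this group has positive measure, it is $\mathbb R$ by Steinhaus's theorem. Then $\log G-\log G(0)$ is additive and monotone, so $F$ is logistic. This is the two-period argument of [6]. From now on $F$ is not logistic, and almost all pairs of translates are free.

*Step 2: $F$ is analytic.* We differentiate the equation with respect to its parameters, a standard method in the regularity theory of functional equations [13].

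There is a set $\mathcal E$ of positive measure on which the three translates are pairwise free, $\mathcal N(v)\ne\{0\}$, and a single formula (2.2) is valid. Let $P_v$ be the first column of $B(v)$. By Fubini's theorem and Lebesgue's density and differentiation theorems, we can fix $v\in\mathcal E$ with two properties:

- $F$ is differentiable at every $v_t+a_j$.
- For each coordinate vector $e_t$, the set $\{b:v+be_t\in\mathcal E\}$ has density one at zero.

By (2.2), the coefficients of $P_{v+be_t}$ are differentiable at $b=0$. Call the resulting derivative polynomial $\dot P_t$.

If $\partial_tP_v\{u(a)\}=0$, the other two coordinates of $u(a)$ give a base point. By Lemma 1 and strict monotonicity, this happens for only finitely many $a$. At any other $a$, we can solve the relation $P_{v+be_t}$ for $F(v_t+b+a)$. This shows that $F$ has a derivative at $v_t+a$ along a set of density one.

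It is an ordinary derivative, because $F$ is monotone and each small $b$ lies between two points of that set of the form $b\{1+o(1)\}$. Thus, outside a finite set,
$$
u_t'(a)=-\frac{\dot P_t\{u(a)\}}{\partial_tP_v\{u(a)\}},\qquad t=1,2,3.
$$
Solutions of this analytic differential system are analytic. Hence $F$ is analytic outside a finite set $\Sigma$.

Given $s\in\Sigma$, choose a new $v\in\mathcal E$ with $s+v_1-v_3$ and $s+v_2-v_3$ outside $\Sigma$. In a punctured neighborhood of $a=s-v_3$, the relation expresses $F(v_3+a)$ as a quotient of two functions analytic at that point. The quotient is bounded, so its singularity is removable. By monotonicity, the extension has the value $F(s)$. Thus $F$ is analytic on $\mathbb R$, and Section A.2 applies.

*Step 3: $F$ is a ratio of two solutions of one third-order linear equation with constant real coefficients.*

The field generated by a free pair of translates contains almost every translate. It is therefore mapped into itself by almost every translation. Every translation is a composition of two of these, so the field is translation invariant. It equals the field $K$ generated by all translates, and $[K:\mathbb R(F_s)]$ does not depend on $s$.

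Suppose first that $[K:\mathbb R(F)]\le2$. Evaluation at $a$ defines a continuous path on the real curve with function field $K$. As $a\to\pm\infty$, each cluster set of this path is connected and lies in a finite fiber of $F$. The path therefore has two limits, which are distinct because $F$ tends to $0$ and $1$.

The translations give infinitely many automorphisms fixing both limits. By (F3), $K=\mathbb R(\zeta)$, where $\zeta$ has its zero at the left limit and its pole at the right limit. Each translation multiplies $\zeta$ by a constant, so we may take $\zeta(a)=e^{\lambda a}$ with $\lambda>0$. Consequently,
$$
F\text{ is a rational function of degree at most two in }e^{\lambda a}. \tag{A.3}
$$
This proves the claim, with roots $0,\lambda,2\lambda$.

Otherwise, every free pair $(\phi,\psi)$ falls under Case I. Call a three-dimensional space of meromorphic functions *suitable* if every translate of $F$ is a ratio of two of its elements. Case I provides a suitable space $V$, with an analytic basis $z$. We show that there are at most two suitable spaces, up to multiplication by a function.

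Let $V'$ be suitable. It contains planes $d_1\operatorname{span}(1,\phi)$ and $d_2\operatorname{span}(1,\psi)$, which are distinct by freeness. They span $V'$ and share a nonzero element $d_1\ell_1(\phi)=d_2\ell_2(\psi)$, with $\ell_1,\ell_2$ affine. Hence $V'$ is a multiple of
$$
\ell_2(\psi)\operatorname{span}(1,\phi)+\ell_1(\phi)\operatorname{span}(1,\psi).
$$
This is the space of bilinear forms vanishing at one point, given by the projective zeros of $\ell_1$ and $\ell_2$. Since $F_{s'}$ is a ratio of two such forms, (A.1) shows that this point is a base point of $M_{s'}$. There are at most two of these.

Translations act on this set of at most two classes. The action is trivial, because every translation is the square of another. Thus $z(a+s)$ is proportional to $R(s)z(a)$ for a real matrix $R(s)$, which we normalize to have determinant one.

The matrix $R(s)$ is unique. Indeed, if every $z(a)$ lies in an eigenspace of a matrix, analyticity puts them all in one eigenspace, and they span $\mathbb R^3$. It follows that $R(s+s')=R(s)R(s')$.

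Choose four points $z(a_j)$ in general projective position. The matrix $R(s)$ is determined by their images $z(a_j+s)$, so it is continuous near zero. Hence $R(s)=e^{sL}$ for a real matrix $L$, and $z(a_1+s)$ is proportional to $e^{sL}z(a_1)$. The claim follows from the Cayley–Hamilton theorem.

*Step 4: the explicit forms.* Write $G=N/\bar N$, where $N$ and $\bar N$ solve the equation from Step 3. Multiplying both by an exponential shifts the roots by a real constant. The reflection $G(s)\mapsto1/G(-s)$ changes their signs and preserves both families. We use the facts that $0<G<\infty$, $G(-\infty)=0$ and $G(\infty)=\infty$. In particular, $N$ and $\bar N$ have the same real zeros.

- *A triple root.* Then $G$ is rational, which is incompatible with its two limits.
- *Roots $\pm i\omega$ and $\lambda\ge0$, with $\omega\neq0$.* If $\lambda=0$, then $G$ is periodic, which is impossible. If $\lambda>0$, the limit at $-\infty$ forces $N=ce^{\lambda s}$. The limit at $+\infty$ then forces $\bar N$ to be a sinusoid. This is impossible because $\bar N$ has zeros and $N$ has none.
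- *Roots $0,0,\lambda$, with $\lambda>0$.* The limits force $\bar N$ to be affine and $N=c_1+c_2e^{\lambda s}$. If $\bar N$ is constant, then $c_1=0$ and $F$ is logistic. Otherwise $N$ and $\bar N$ have a common zero, which gives (3.5) with $\mu=0$.
- *Roots $-\mu<0<\lambda$.* The limits force $N=c_1+c_2e^{\lambda s}$ and $\bar N=c_3+c_4e^{-\mu s}$. If $c_2c_4=0$, they also force $F$ to be logistic. Otherwise we obtain (3.4) if there is no real zero, and (3.5) if there is a common one. ∎

### A.4. Proof of Theorem 3

Under (B2), $v$ has a density. Part 1 therefore follows from Theorem 2 and (2.3). Write $\mathbf 1=(1,1,1)^{\mathrm T}$. Condition (B2) also implies that, for each $h\ne0$, the vector $w$ in (2.5) lies outside $\mathbb R\mathbf 1$ almost surely.

**Lemma 2.** *Let $F$ be admissible and neither logistic nor quadratic. Define*
$$
P_v(u)=\det\big[\mathbf N(v_t)-u_t\mathbf D(v_t)\big]_{t=1}^3 .
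$$
*There is an open set $\mathcal O$ of full measure, invariant under adding multiples of $\mathbf 1$, with the following properties. For $v\in\mathcal O$, the space $\mathcal N(v)$ is spanned by $P_v$, and the corresponding $J_w(\cdot;v)$ is not identically zero for any $w\notin\mathbb R\mathbf 1$.*

*Proof.* We first show that $\dim\mathcal N(v)\le1$ almost everywhere. In Case I this is (A.1). Otherwise, (A.3) gives
$$
G=\frac{\zeta(c_1+c_2\zeta)}{c_4+c_3\zeta}
$$
in lowest terms, with $c_2c_4\ne0$. Also $c_1c_3\ne0$, since $F$ is neither logistic nor quadratic. Rescale so that $c_3=c_4=1$, regard $G$ as a function of $\zeta$, and suppose the numbers $b_t=e^{\lambda v_t}$ are distinct.

With $\alpha_{ts}=\alpha_{st}$, the residue of (3.3) at $\zeta=-1/b_t$ gives
$$
\alpha_t=-\sum_{s\ne t}\alpha_{ts}G(-b_s/b_t).
$$
The leading terms at zero and infinity give $\sum_t\alpha_tb_t=0$ and $\sum_{r<s}\alpha_{rs}b_rb_s=0$. Since
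$$
b_rG(-b_s/b_r)+b_sG(-b_r/b_s)=-c_2(b_r+b_s),
$$
the first of these becomes $\sum_{r<s}\alpha_{rs}(b_r+b_s)=0$. We have two independent equations for the three $\alpha_{rs}$, so the dimension is at most one.

Next, (A.2) gives $P_{v+a\mathbf 1}=e^{a\operatorname{tr}C}P_v$. Put $W=N'D-ND'=fD^2$ and $\rho=W'/W$. Then
$$
\mathbf N-F\mathbf D=(0,\ W/D,\ W'/D)^{\mathrm T}.
$$
Hence $P_v\in\mathcal N(v)$. Expansion along the first row gives the identity of meromorphic functions
$$
J_w(a;v)=-e^{-a\operatorname{tr}C}\Big\{\prod_t\frac WD(v_t+a)\Big\}
\det\big[\{w_t,\ 1,\ \rho(v_t+a)\}^{\mathrm T}\big]_{t=1}^3 .
$$
It remains to show that $\rho(\cdot+b)-\rho$ and $\rho(\cdot+b')-\rho$ are linearly independent for almost every $(b,b')$.

Suppose not. After clearing denominators, the dichotomy shows that all these differences lie in a space of dimension at most one. This space contains $\rho'$ and $\rho''$, so $\rho$ is affine or a constant plus an exponential. But $\rho$ is bounded near $\pm\infty$, since $W$ is a nonzero exponential polynomial with real exponents. Thus $\rho$ is constant, and translations multiply $W$ by constants.

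Let $V$ be the three-dimensional solution space containing $N$ and $D$. The Wronskian map on $\bigwedge^2V$ commutes with translations. It is injective, because every element of $\bigwedge^2V$ is decomposable. Therefore $\operatorname{span}(N,D)$ is translation invariant. No pair of translates of $F$ is then free, so $F$ is logistic, a contradiction. ∎

*Part 2.* Define the bounded vector $R(\mathbf x,a)$ by $h^{\mathrm T}R(\mathbf x,a)=J_w(a;v)$. Partition the covariate space into sets $S_1,\dots,S_{p+2}$ of positive probability. We choose $a_1,\dots,a_{p+2}$ in turn.

At stage $j$, consider the space of $h$ such that $h^{\mathrm T}R(\mathbf x,a_i)=0$ almost surely on $S_i$ for all $i<j$. If it contains some $h\neq0$, Lemma 2 provides a rational $a_j$ with $h^{\mathrm T}R(\mathbf x,a_j)\ne0$ on a subset of $S_j$ of positive probability. This lowers the dimension, so the space is zero after $p+2$ stages.

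Let $\pi_1(\cdot\mid\mathbf x)$ be the point mass at $a_j$ on $S_j$. Let $R_\epsilon$ be the integral of $R$ against $(1-\epsilon)\pi_0+\epsilon\pi_1$. The polynomial $\epsilon\mapsto\det E(R_\epsilon R_\epsilon^{\mathrm T})$ is nonzero at $\epsilon=1$. By (2.5), $\mathcal I$ is nonsingular at every $\epsilon\in[0,1)$ that is not one of its roots.

*Part 3.* The logistic case is classical [1, 10]. By reflection, we may assume that $G$ equals (3.6). Fix a covariate value with distinct $v_t$, and put
$$
b_t=e^{\lambda v_t},\qquad \zeta=(c_2/c_1)e^{\lambda a},\qquad\kappa=c_1^2/c_2 .
$$
Then $G(v_t+a)=\kappa b_t\zeta(1+b_t\zeta)$. The numbers
$$
\nu_j=\int\zeta^j\prod_t\{1-F(v_t+a)\}\,\pi(da\mid\mathbf x),\qquad j=1,\dots,4,
$$
are finite and positive.

Below, $\{r,s,t\}=\{1,2,3\}$. Let $\kappa q_t$ be the probability that only $Y_t$ equals one, and let $\kappa^2q_{rs}$ be the probability that only $Y_t$ equals zero. Then
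$$
q_t=b_t\nu_1+b_t^2\nu_2,\qquad q_{rs}=b_rb_s\{\nu_2+(b_r+b_s)\nu_3+b_rb_s\nu_4\}. \tag{A.4}
$$
Mass at $a=\pm\infty$ contributes nothing to these probabilities. They are unchanged by the scaling $(b_t,\nu_j)\mapsto(cb_t,c^{-j}\nu_j)$.

For a triple $\phi=(\phi_t)$, define
$$
\mathcal L(\phi)=\sum_t\frac{b_t^2\phi_t}{(b_t-b_r)(b_t-b_s)}.
$$
This is the second divided difference of $b^2\phi$ at the $b_t$. It is also the value at zero of the quadratic that interpolates $\phi_t$ at the nodes $1/b_t$. We have $\mathcal L(1)=1$, $\mathcal L(b)=\sum_tb_t$ and $\mathcal L(1/b)=0$. Hence
$$
\mathcal L(b_r+b_s)=\mathcal L(b_rb_s)=0,\qquad \mathcal L\{q_{rs}/(b_rb_s)\}=\nu_2. \tag{A.5}
$$

*Identification.* Suppose $(b,\nu)$ and $(\tilde b,\tilde\nu)$ give the same values in (A.4). The $q_t$ are distinct, so both triples have distinct entries. Scale so that $\nu_2=\tilde\nu_2=1$. If $\nu_1=\tilde\nu_1$, then $b=\tilde b$. Otherwise we may assume by symmetry that $\gamma=\tilde\nu_1/\nu_1<1$.

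The equation $b^2+\nu_1b=\tilde b^2+\tilde\nu_1\tilde b$ defines $\tau=b/\tilde b$ as a function of $b>0$, with values in $(\gamma,1)$. It satisfies
$$
b=\frac{H}{1-\tau^2},\qquad H=\nu_1\tau(\tau-\gamma).
$$
The function $1/b=(1/\tau-\tau)/\{\nu_1(\tau-\gamma)\}$ is a product of positive, strictly decreasing, convex functions of $\tau$. Thus $\tau$ is a strictly decreasing convex function of $1/b$. Newton's interpolation formula gives
$$
\mathcal L(\tau)>\tau_t\quad\text{for each }t.
$$
Moreover,
$$
\frac{db}{dH}=\frac1{1-\tau^2}+\frac{2\tau}{(1-\tau^2)^2}\Big(\frac1\tau+\frac1{\tau-\gamma}\Big)^{-1}
$$
increases with $\tau$. Hence $H$ is concave in $b$, and $b\tau^2=b-H$ is convex. This gives $\mathcal L(\tau^2/b)\ge0$.

Insert the expression of $q_{rs}$ in terms of $(\tilde b,\tilde\nu)$ into (A.5), and multiply by $\tau_1\tau_2\tau_3$. We obtain
$$
\tau_1\tau_2\tau_3=\mathcal L(\tau)+\tilde\nu_3\sum_t\tilde b_t\{\mathcal L(\tau)-\tau_t\}+\tilde\nu_4\tilde b_1\tilde b_2\tilde b_3\,\mathcal L(\tau^2/b)>\tau_1 .
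$$
This is impossible, since every $\tau_t<1$. So the outcome probabilities determine $v$ modulo $\mathbf 1$. By (B2), they determine $\theta$.

*Information.* Suppose $h^{\mathrm T}\mathcal Ih=0$. Almost surely, the derivative of the outcome probabilities in direction $w$ is then a finite linear combination of the vectors $\mathbf p(v,a)$. Since (A.4) is linear in $\nu$, its differential vanishes at $\dot b_t=\lambda w_tb_t$ for some $\dot\nu$.

Add a multiple of the scaling direction to make $\dot\nu_2=0$. The new vector $\omega_t=\dot b_t/b_t$ differs from $\lambda w$ by a multiple of $\mathbf 1$. The equations for $q_t$ give
$$
\omega_t=c\phi_t,\qquad \phi_t=1/(b_t+\eta),\qquad\eta=\nu_1/(2\nu_2),
$$
for some constant $c$. Divide the equations for $q_{rs}$ by $b_rb_s$ and apply $\mathcal L$. The result is
$$
c\Big[\nu_2\Big\{\sum_t\phi_t-\mathcal L(\phi)\Big\}+\nu_3\sum_tb_t\{\phi_t-\mathcal L(\phi)\}-2\nu_4b_1b_2b_3\,\mathcal L(\phi/b)\Big]=0 .
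$$
Here $\mathcal L(\phi)=\eta^2\phi_1\phi_2\phi_3<\phi_t$ and $\mathcal L(\phi/b)=-\eta\phi_1\phi_2\phi_3<0$. The bracket is positive, so $c=0$. Thus $w\in\mathbb R\mathbf 1$ almost surely, and $h=0$.

*Part 4.* We adapt the convexity argument of [6]. Choose $v^*$ with $v_1^*=0$. If $F$ is not admissible, take it in the open set where $\mathcal N(v)=\{0\}$, and put $r=8$. Otherwise take it in $\mathcal O$, and put $r=7$. Let $\delta_t=v_t^*$ and $\beta\ne0$, and let $\mathbf x$ be uniform on a sufficiently small ball about zero.

Choose $a_1,\dots,a_r$ so that the $\mathbf p(v,a_j)$ form a basis of $\operatorname{span}_a\mathbf p(v,a)$ for all $v$ near $v^*$. Let $\pi_0$ be the equal-weight mixture of $N(0,1)$ and the point masses at the $a_j$. If $F$ is not admissible, set $\pi=\pi_0$ and $w=(0,1,0)^{\mathrm T}$; then $\mathcal I=0$ by part 1.

If $F$ is admissible, Lemma 2 provides points $a_+,a_-$ at which the functionals $w\mapsto J_w(a_\pm;v^*)$ are independent on $\{w_1=0\}$. Choose $w$ in that plane with $J_w(a_\pm;v^*)=\pm1$. Define
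$$
m_\epsilon(a;v)=\epsilon^{-1}(P_{v+\epsilon w}-P_v)\{u(a)\}.
$$
This function is bounded and extends continuously to $m_0=-J_w$. For small $\epsilon$ and $v$ near $v^*$, its values at $a_+$ and $a_-$ have opposite signs and stay away from zero.

Add a suitable bounded mass to $\pi_0$ at one of these two points, and normalize. This gives a law $\pi(\cdot\mid\mathbf x)$ with $\int m_\epsilon\,d\pi=0$, whose masses at the $a_j$ are bounded below uniformly. For $\epsilon=0$, (2.5) shows that $\mathcal I$ is singular.

Now let $\epsilon\ne0$ be small and put $v'=v+\epsilon w$. In both cases, $\int\mathbf p(v,a)\,d\pi$ lies in $\operatorname{span}_a\mathbf p(v',a)$. Therefore
$$
\int\mathbf p(v,a)\,d\pi-\int\mathbf p(v',a)\,d\pi=\sum_jd_j\,\mathbf p(v',a_j),
$$
where $d_j=O(\epsilon)$ uniformly in $\mathbf x$ and $\sum_jd_j=0$. Adding mass $d_j$ to $\pi$ at each $a_j$ gives another probability law with full support. Together with the time effects $\delta_t+\epsilon w_t$, it produces the same distribution of $(\mathbf x,Y)$. ∎

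### A.5. Proof of Theorem 4

Write $Z=Z(\theta_0)$, $\Omega=E(ZZ^{\mathrm T})$ and $\Delta=E\{\partial Z(\theta_0)/\partial\theta^{\mathrm T}\}$. The map $Z(\theta)$ and its first two derivatives are uniformly bounded on compact sets. Differentiating $E_\theta Z(\theta)=0$ gives $\Delta=-E(ZS_\theta^{\mathrm T})$.

An element of $\Lambda^\perp$ orthogonal to all components of $Z$ is conditionally orthogonal to $\mathbf m$, and hence is zero. The closed span of these components is therefore $\Lambda^\perp$. Since $\mathcal I$ is nonsingular, $\Delta$ is injective.

The functions $Z$ and $U_j$ are uniformly bounded and uniformly Lipschitz on $\Theta$. Thus $Q_n$ converges uniformly in probability to its population version $Q$, and $Q(\theta_0)=0$.

Suppose $Q(\theta)=0$. By approximation, the inequality $EU_j(\theta)\le0$ extends from the $\omega_j$ to all functions $c(Y)1\{\mathbf x\in S\}$, with $S$ measurable. Letting $c$ range over rational vectors, we find that the law of $Y$ given $\mathbf x$ lies almost surely in the closed convex hull of $\{\mathbf p(v(\mathbf x;\theta),a):a\in\mathbb R\}$. By (C2), $\theta=\theta_0$. Hence $\tilde\theta$ is consistent.

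Since $Q_n(\theta_0)=O_p(n^{-1})$, we have $\|\bar Z(\tilde\theta)\|=O_p(n^{-1/2})$. The expansion
$$
\bar Z(\tilde\theta)=\bar Z(\theta_0)+\{\Delta+o_p(1)\}(\tilde\theta-\theta_0)
$$
then gives $\tilde\theta-\theta_0=O_p(n^{-1/2})$. Consequently, $\hat\Omega-\Omega$ and $\hat\Delta-\Delta$ are $O_p(n^{-1/2})$ in Hilbert–Schmidt norm.

Put $r_n=n^{-1/5}$ and $\Gamma_n=(\Omega+r_nI)^{-1}\Delta$. Then $\|\Gamma_n\|=O(r_n^{-1})$, and the resolvent identity gives
$$
\|\hat\Gamma-\Gamma_n\|=O_p(n^{-1/2}r_n^{-2})=o_p(1).
$$
Define $\mathcal T:\ell^2\to L^2$ by $\mathcal Tc=c^{\mathrm T}Z$. Then $\Omega=\mathcal T^*\mathcal T$ and, componentwise, $\Delta=-\mathcal T^*S_\theta$. By the spectral theorem,
$$
-\Gamma_n^{\mathrm T}Z=\mathcal T\mathcal T^*(\mathcal T\mathcal T^*+r_nI)^{-1}S_\theta\to S_{\rm eff}\quad\text{in }L^2 .
$$
It follows that
$$
\hat\Gamma^{\mathrm T}\hat\Delta=\mathcal I+o_p(1),\qquad
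-\hat\Gamma^{\mathrm T}\bar Z(\theta_0)=\bar S_{\rm eff}+o_p(n^{-1/2}).
$$
Finally, $\bar Z(\tilde\theta)=\bar Z(\theta_0)+\hat\Delta(\tilde\theta-\theta_0)+O_p(n^{-1})$. Substitution into Step 4 yields
$$
\hat\theta-\theta_0=\mathcal I^{-1}\bar S_{\rm eff}+o_p(n^{-1/2})+O_p(n^{-1}r_n^{-1}),
$$
and the last term is $o_p(n^{-1/2})$. ∎

## References

[1] Andersen, E. B. (1970). Asymptotic properties of conditional maximum-likelihood estimators. *J. Roy. Statist. Soc. Ser. B* **32** 283–301.

[2] Beresteanu, A., Molchanov, I. and Molinari, F. (2011). Sharp identification regions in models with convex moment predictions. *Econometrica* **79** 1785–1821.

[3] Bickel, P. J., Klaassen, C. A. J., Ritov, Y. and Wellner, J. A. (1993). *Efficient and Adaptive Estimation for Semiparametric Models*. Johns Hopkins Univ. Press, Baltimore.

[4] Bonhomme, S. (2012). Functional differencing. *Econometrica* **80** 1337–1385.

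[5] Carrasco, M. and Florens, J.-P. (2000). Generalization of GMM to a continuum of moment conditions. *Econometric Theory* **16** 797–834.

[6] Chamberlain, G. (2010). Binary response models for panel data: Identification and information. *Econometrica* **78** 159–168.

[7] Davezies, L., D'Haultfœuille, X. and Mugnier, M. (2023). Fixed-effects binary choice models with three or more periods. *Quant. Econ.* **14** 1105–1132. Numbering follows arXiv:2009.08108.

[8] Dhaene, G. and Weidner, M. (2023). Approximate functional differencing. arXiv:2301.13736.

[9] Dobronyi, C., Gu, J., Kim, K. I. and Russell, T. M. Identification of dynamic panel logit models with fixed effects. arXiv:2104.04590.

[10] Hahn, J. (1997). A note on the efficient semiparametric estimation of some exponential panel models. *Econometric Theory* **13** 583–588.

[11] Hartshorne, R. (1977). *Algebraic Geometry*, Chapter IV. Springer, New York.

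[12] Honoré, B. E. and Weidner, M. Moment conditions for dynamic panel logit models with fixed effects. arXiv:2005.05942.

[13] Járai, A. (2005). *Regularity Properties of Functional Equations in Several Variables*. Springer, New York.

[14] Johnson, E. G. (2004). Identification in discrete choice models with fixed effects. Working paper, Bureau of Labor Statistics.

[15] Ma, Y. and Zhu, L. (2013). Efficient estimation in sufficient dimension reduction. *Ann. Statist.* **41** 250–268.

[16] Magnac, T. (2004). Panel binary variables and sufficiency: Generalizing conditional logit. *Econometrica* **72** 1859–1876.

[17] Manski, C. F. (1987). Semiparametric analysis of random effects linear models from binary panel data. *Econometrica* **55** 357–362.

[18] Quan, L. and Kanade, T. (1997). Affine structure from line correspondences with uncalibrated affine cameras. *IEEE Trans. Pattern Anal. Mach. Intell.* **19** 834–845.

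[19] Rasch, G. (1960). *Probabilistic Models for Some Intelligence and Attainment Tests*. Danmarks Pædagogiske Institut, Copenhagen.

[20] Stichtenoth, H. (2009). *Algebraic Function Fields and Codes*, 2nd ed. Springer, Berlin.

[21] Tsiatis, A. A. and Ma, Y. (2004). Locally efficient semiparametric estimators for functional measurement error models. *Biometrika* **91** 835–848.
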